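\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={5.9in,8.3in},centering]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cn}{cn}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\sd}{sd}

\title{A M\"untz condition for billiards with rational caustics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{billiard map, rational caustic, Birkhoff conjecture, Nash--Moser theorem}

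\begin{document}

\begin{abstract}
We show that the sum of $1/q$ decides which caustics of rotation numbers $1/q$ single out the ellipses among nearby tables. Let $Q$ be a set of odd numbers containing $3$, with $\sum_{q\in Q}1/(q\log\log q)=\infty$, for example the odd primes. Near any non-circular ellipse, finitely many of the corresponding caustics force a table to be an ellipse. Conversely, any finite family with $\sum 1/q$ small is carried, together with $1/3$, by non-elliptic tables arbitrarily close to the ellipse. For regularly spaced $Q$ the threshold is exactly the divergence of $\sum 1/q$.
\end{abstract}

\maketitle

\section{Introduction}

We study the billiard map of a planar table bounded by a closed curve of positive curvature. For $q\ge3$, we say that the table has a \emph{$1/q$-caustic} if this map has a homotopically non-trivial invariant curve made of periodic points of rotation number $1/q$. An ellipse has one for every $q$. The rational form of the Birkhoff conjecture says that no other table does.

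A single such caustic is easy to obtain. Baryshnikov and Zharnitsky (\cite{BZ}) constructed many tables having one. Kaloshin and Zhang (\cite{KZ}) created one in any table by a perturbation which is polynomially small in $q$, or exponentially small in the analytic case. At the other extreme, Avila, De Simoi and Kaloshin (\cite{ADK}) and Kaloshin and Sorrentino (\cite{KS}) proved that a table close to an ellipse, with a $1/q$-caustic for \emph{every} $q\ge3$, is an ellipse. The variants \cite{HKS,Koval,Huang} assume caustics for all rational rotation numbers in an interval. The recent preprints \cite{OAI} remove the closeness assumption when a whole neighborhood of the boundary is foliated by invariant curves. Between the two extremes, it was asked in \cite[Question 4.7]{BMMT} whether a table other than an ellipse can have even two rational caustics; see \cite{KK} for obstructions near the circle.

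In this paper we locate the transition. Call a set $R$ of periods \emph{rigid} at an ellipse $E$ if, for some $s$, every table which is sufficiently $C^s$-close to $E$ and has a $1/q$-caustic for all $q\in R$ is an ellipse. Call a set $\{q_1<q_2<\cdots\}$ \emph{regular} if the ratios $(q_{n+1}-q_n)/(q_n-q_{n-1})$ are bounded away from $0$ and $\infty$.

\begin{thm}\label{thm:main}
Let $E$ be an ellipse which is not a circle.
\begin{enumerate}
\item Let $Q$ be a set of odd integers $q\ge3$ with $3\in Q$. Suppose that
\[
\sum_{q\in Q}\frac1{q\log\log q}=\infty,\qquad\text{or that $Q$ is regular and }\sum_{q\in Q}\frac1q=\infty .
\]
Then some finite subset of $Q$ is rigid at $E$.
\item There is $c=c(E)>0$ with the following property. Let $F$ be any finite set of positive integers with $\sum_{q\in F}1/q<c$. Then every $C^\infty$ neighborhood of $E$ contains smooth families, of arbitrarily large dimension, of tables having a smooth convex $1/q$-caustic for all $q\in\{3\}\cup F$. In particular $\{3\}\cup F$ is not rigid at $E$.
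\end{enumerate}
\end{thm}

Applying the two parts to the tails of $Q$ gives a criterion of M\"untz type.

\begin{cor}
Let $Q$ be a regular set of odd integers and $E$ a non-circular ellipse. Then $\sum_{q\in Q}1/q=\infty$ if and only if for every $N$ there is a finite $F\subset Q\cap(N,\infty)$ such that $\{3\}\cup F$ is rigid at $E$.
\end{cor}

For instance, finitely many odd primes form a rigid set. On the other hand, a non-elliptic table can have all the $1/q$-caustics with $N\le q\le(1+c/2)N$, for any large $N$. This answers the question of \cite{BMMT} for inner billiards.

\begin{rmk}
Both statements are local, and we do not prove the global rational Birkhoff conjecture. In part (1) the finite set and the smoothness are not effective, and we do not know whether the factor $\log\log q$ or the period $3$ can be removed. We take odd periods because, to first order, an even period does not see perturbations which are odd under the central symmetry. Part (2) concerns finite sets only.
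\end{rmk}

To first order, a perturbation $f$ of the ellipse keeps the $1/q$-caustic when the sum of $f$ along the periodic orbits is constant. This is one condition for each point of an arc of relative length $1/q$, which explains the series $\sum1/q$. The difficulty is that the conditions for different $q$ overlap. Near a circle they even coincide on the Fourier modes divisible by two periods.

For part (1), we observe that a singularity of $f$ can only be cancelled by an equally strong one on the same periodic orbit. Each caustic measures strength in its own coordinate, and the position of the strongest singularity moves monotonically with $q$. When $\sum 1/q$ diverges, there is no room for all these pairs, unless they are mirror images in an axis of the ellipse. That case is excluded by a commutator computation and an arithmetic argument. For part (2), the same monotonicity gives each caustic its own arc on which to correct it, up to finitely many obstructions. We remove those by making the eccentricity complex.

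The use of complex singularities of the first-order condition goes back to \cite{DR,PR,KS}, and analytic dependence on the eccentricity is used in \cite{Koval}. The estimates of Section~\ref{sec:proof} are of Lasota--Yorke type.

The paper is organized as follows. Section~\ref{sec:comp} sets up the equations. Section~\ref{sec:pair} contains the pairing lemma, which is applied in Section~\ref{sec:ker} to the kernel of the linearized operator. The cokernel is treated in Section~\ref{sec:coker}. The main theorem is proved in Section~\ref{sec:proof}, and two elementary computations are left to the appendix.

\section{Basic computations}\label{sec:comp}

We write $\|\cdot\|_s$ for the $C^s$ norm, and $w(x)=\min(x,1-x)$ on $[0,1]$. Up to similarity, a non-circular ellipse is $\gamma(\varphi)=(\sin\varphi,b\cos\varphi)$ with $b^2=1-\mu$ and $0<\mu<1$. Let $\mu_0$ be the parameter of $E$. The vector $N=(b\sin\varphi,\cos\varphi)$ is normal to $\gamma$, and we denote by $\Omega(\mu,f)$ the table bounded by $\gamma+fN$. Differentiating the equation of a conic shows that the tangent space to the family of all ellipses is the five-dimensional space
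\[
\cE_\mu=\bigl\{p(\varphi)/(1-\mu\sin^2\varphi):\ p\text{ a trigonometric polynomial of degree}\le2\bigr\}.
\]

Let $K=K(m)$ and $K'=K'(m)$ be the complete elliptic integrals, and put
\[
z=\sin^2\varphi,\quad \Theta_m(\varphi)=\frac1{K}\int_0^\varphi\frac{dt}{\sqrt{1-m\sin^2t}},\quad \varpi_m=\frac{iK'}{K},\quad\beta_m=\Im\varpi_m .
\]
The coordinate $\theta=\Theta_m(\varphi)$ lives in $\R/4\Z$. The axial symmetries are $\theta\mapsto-\theta$ and $\theta\mapsto2-\theta$. The map $\pi_m(\theta)=e^{i\varphi}=(\cn+i\sn)(K\theta)$ is a double cover of the Riemann sphere by $\C/(4\Z+4\varpi_m\Z)$, with deck transformation $\theta\mapsto2+2\varpi_m-\theta$. It maps the cylinder $|\Im\theta|<\beta_m$ conformally onto the complement of the two slits $\{z\in[1/m,\infty]\}$.

We recall the description of the elliptic billiard (\cite{CF,KS}). For the confocal caustic with major semi-axis $\sqrt{1-\lambda^2}$, put $m=\mu/(1-\lambda^2)$. The tangent orbits are then given by $\theta\mapsto\theta+4\omega$, where $\sn(2K\omega)=\lambda/b$, and $\lambda\mapsto\omega$ is an increasing analytic diffeomorphism of $(0,b)$ onto $(0,1/2)$. Equivalently,
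\begin{equation}\label{eq:m}
m\cd^2(2K\omega\,|\,m)=\mu .
\end{equation}
Let $m_q$ be the solution for $\omega=1/q$. It decreases with $q$. For large $q$ it is an analytic function of $(\mu,q^{-2})$, and
\begin{equation}\label{eq:eps}
\epsilon_q:=m_q-\mu=\Gamma q^{-2}+O(q^{-4}),\qquad \Gamma=4\mu(1-\mu)K(\mu)^2 .
\end{equation}
We abbreviate the subscript $m_q$ to $q$, and write $T_q=\Theta_q^{-1}\circ(\Theta_q+4/q)$.

The limit coordinate $x=\Theta_\mu(\varphi)$ is that of Lazutkin. Put $X_m=\Theta_m\circ\Theta_\mu^{-1}$ and $V=\partial_mX_m|_{m=\mu}$. Then
\begin{equation}\label{eq:V}
\partial_m\log\Theta_m'=\frac{z}{2(1-mz)}+\mathrm{const},\qquad V'(x)=\tfrac12\sd^2(Kx\,|\,\mu)+\mathrm{const},
\end{equation}
with real constants, and $V(0)=V(1)=0$. The function $V'$ maps the rectangle $(0,1)\times(0,\beta_\mu)$ conformally onto the upper half plane. It has simple critical points at $0$ and $1$, and none on the open sides. Hence, for fixed $0<\beta<\beta_\mu$,
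\begin{equation}\label{eq:signs}
V''(x)\asymp w(x),\qquad -V(x)\asymp w(x),\qquad \Im V'(x+i\beta)\asymp w(x)\qquad(0\le x\le1).
\end{equation}

We now reduce the existence of a caustic to a scalar equation. Consider the perimeter of the polygon inscribed in $\Omega(\mu,f)$ with vertices $\Theta_q^{-1}(\theta+4j/q+v_j)$, $j\in\Z/q\Z$, where $\sum v_j=0$. For $f=0$, the point $v=0$ is critical in all $q$ variables. The Hessian there is a cyclic Jacobi matrix with positive off-diagonal entries which annihilates $(1,\dots,1)$. So it is negative definite on $\sum v_j=0$. For $f$ small in $C^3$ there is therefore a unique small critical point $v(\theta,f)$ in this hyperplane. Let $L_q(f)(\theta)$ be the critical value. By uniqueness it is $4/q$-periodic, and the vertices are $u_q(\theta+4j/q)$ for a diffeomorphism $u_q$ close to $\Theta_q^{-1}$.

\begin{lem}\label{lem:reduce}
Fix $q$. For $(\mu,f)$ close to $(\mu_0,0)$ in $\R\times C^3$, the table $\Omega(\mu,f)$ has a $1/q$-caustic if and only if $L_q(f)$ is constant. Moreover
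\begin{equation}\label{eq:DL}
DL_q(f)h\,(\theta)=\sum_{j=0}^{q-1}(a_q\cdot h\circ u_q)(\theta+4j/q),
\end{equation}
where the function $a_q$ is positive, and is constant when $f=0$.
\end{lem}

\begin{proof}
The polygon $v(\theta,f)$ is a billiard orbit exactly when $L_q(f)'(\theta)=0$. This gives one implication. For the other, the billiard maps converge uniformly on the closed annulus as $(\mu,f)\to(\mu_0,0)$. So all periodic points of rotation number $1/q$ are close to the corresponding invariant curve of $E$. Along a non-trivial curve of such points, $v$ is small and $\theta$ takes every value. Hence $L_q(f)'\equiv0$.

Formula \eqref{eq:DL} is the first variation of a critical value. The weight $a_q$ is the scalar product of $N$ with the difference of the incoming and outgoing unit velocities. In the ellipse this is a multiple of Joachimsthal's integral.
\end{proof}

Thus the linearized operator at the ellipse is a constant multiple of
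\[
A_qf(\theta)=\sum_{j=0}^{q-1}f\bigl(\Theta_q^{-1}(\theta+4j/q)\bigr),
\]
as in \cite{PR,KS}. The map $L_q$ is $C^2$ from $C^{s+4}$ to $C^s$. So if $\Omega(\mu,f)$ has a $1/q$-caustic and $\|f\|_{s+4}$ is small, then
\begin{equation}\label{eq:quad}
\|(A_qf)'\|_{s-1}\le C_{q,s}\|f\|_{s+4}^2 ,
\end{equation}
uniformly for $\mu$ near $\mu_0$.

\section{The pairing lemma}\label{sec:pair}

In this section and the next, $Q=\{q_1<q_2<\cdots\}$ is as in Theorem~\ref{thm:main}(1). Put $\Delta_n=q_{n+1}-q_{n-1}$. By Lemma~\ref{lem:balanced}, there is $\Lambda$ such that
\begin{equation}\label{eq:D}
\sum_{n\text{ balanced}}\frac1{q_n}=\infty,\quad\text{where $n$ is \emph{balanced} if }\Delta_n\le\Lambda\min(\Delta_{n-2},\Delta_{n+2}).
\end{equation}

Call $\theta,\theta'\in[0,1]$ \emph{$q$-partners} if
\[
\theta'-\theta\in\tfrac2q\Z\setminus\{0\}\qquad\text{or}\qquad\theta'+\theta\in\tfrac2q\Z\setminus\{0,2\}.
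\]
If $q$ is odd and $j\not\equiv0\pmod q$, the axial symmetries bring $\theta+4j/q$ to a $q$-partner of $\theta$.

Let $\Phi_\epsilon$ be a smooth family of maps of a neighborhood of $\R\times\{0\}$ into $\R^2$, with $\Phi_0=\mathrm{id}$, commuting with $(x,\tau)\mapsto(-x,\tau)$ and $(x,\tau)\mapsto(2-x,\tau)$. Write
\[
\Phi_{\epsilon+\eta}\circ\Phi_\epsilon^{-1}(\theta,\tau)=(\theta+\eta P,\ \tau+\eta H),
\]
where $P,H$ are smooth functions of $(\theta,\tau,\epsilon,\eta)$. We assume that
\begin{equation}\label{eq:PH}
-P\asymp w(\theta),\qquad-\partial_\theta H\asymp w(\theta)\qquad(0\le\theta\le1)
\end{equation}
when $\tau=\epsilon=\eta=0$. Both functions are odd about $0$ and $1$. So \eqref{eq:PH} persists for $|\tau|\le2r$ and small $\epsilon,\eta$, if $r>0$ is small. Write $\Phi_{\epsilon_q}=(\theta_q,\tau_q)$. One should think of $\tau_q$ as the strength of a singularity, as seen by the $1/q$-caustic.

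\begin{lem}[Pairing lemma]\label{lem:pair}
There is no family of non-empty compact sets $Z_q\subset[0,1]\times[-r,r]$, for large $q\in Q$, such that $M_q:=\max_{Z_q}\tau_q\to0$ and the following holds for all large $q,q'\in Q$ and all $\zeta\in Z_q$ with $\tau_q(\zeta)\ge-r/2$:
\begin{itemize}
\item[(a)] there is $\zeta'\in Z_q$ with $\tau_q(\zeta')=\tau_q(\zeta)$ such that $\theta_q(\zeta')$ is a $q$-partner of $\theta_q(\zeta)$;
\item[(b)] there is $\zeta'\in Z_{q'}$ with $\theta_q(\zeta')=\theta_q(\zeta)$ and $\tau_q(\zeta')\ge\tau_q(\zeta)$.
\end{itemize}
\end{lem}

\begin{proof}
Suppose that such a family exists.

\emph{Step 1: monotonicity.} In the chart $(\theta_q,\tau_q)$, the function $\tau_{q'}$ increases with $\tau_q$. So (b) gives
\begin{equation}\label{eq:below}
\tau_{q'}(\zeta)\le M_{q'}\qquad\text{for all }\zeta\in Z_q\text{ with }\tau_q(\zeta)\ge-r/2 .
\end{equation}
Call $\zeta\in Z_q$ a \emph{top point} if $\tau_q(\zeta)=M_q$. Let $I_q$ be the convex hull of the $\theta_q$-coordinates of the top points.

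Let $q'<q$, and let $\zeta',\zeta$ be top points of $Z_{q'},Z_q$. By \eqref{eq:below}, $\tau_q(\zeta')\le\tau_q(\zeta)$ and $\tau_{q'}(\zeta')\ge\tau_{q'}(\zeta)$. Since $\epsilon_{q'}>\epsilon_q$, the function $\tau_{q'}$ strictly decreases with $\theta_q$. Hence $\theta_q(\zeta')\le\theta_q(\zeta)$. Also $\theta_{q'}(\zeta')\le\theta_q(\zeta')$, because $P\le0$. So $\max I_{q'}\le\min I_q$, with strict inequality if $0<\max I_{q'}<1$.

\emph{Step 2: five periods.} Let $l_n$ be the length of the convex hull of $I_{q_{n-3}}\cup I_{q_{n+3}}$. By Step 1, $\sum l_n<\infty$. The indices with $q_{n+3}-q_{n-3}>\log^2q_n$ contribute a finite amount to $\sum1/q_n$, since $O(N/\log^2N)$ of them have $N\le q_n\le2N$. By \eqref{eq:D}, there is therefore a sequence of balanced $n\to\infty$ with
\[
q_nl_n\to0,\qquad q_{n+3}-q_{n-3}\le\log^2q_n .
\]
All asymptotic notation refers to this sequence. Put
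\[
(p_0,\dots,p_4)=(q_{n-3},q_{n-1},q_n,q_{n+1},q_{n+3}),\qquad q=p_2,\qquad d=p_3-p_1,
\]
and shorten the subscript $p_i$ to $i$. Let $\eta_i=\epsilon_i-\epsilon_2$ and $\eta=\eta_1-\eta_3$. By \eqref{eq:eps} and balancedness,
\[
\eta\asymp dq^{-3},\qquad\eta_0-\eta_1\gtrsim\eta,\qquad\eta_3-\eta_4\gtrsim\eta .
\]

The partner of a top point is a top point, and $|I_i|=o(1/q)$. So for $i=1,2,3$ the interval $I_i$ contains a fraction $t_i=k_i/p_i$ with $0<k_i<p_i$. By Step 1, $t_1<t_2<t_3$. Put $\delta=t_3-t_1$ and $w=w(t_2)\ge1/q$. Then
\[
\eta\ll q^{-2}\lesssim\delta=o(1/q).
\]

\emph{Step 3: partners are reflections.} Let $i,j\in\{1,2,3\}$. Call $\zeta\in Z_i$ \emph{shallow} if $\theta_i(\zeta)=t_2+O(\delta)$ and $M_i-\tau_i(\zeta)=O(\eta\delta w)$. The set $Z_j$ has a top point with $\theta_j\in[t_1,t_3]$. Comparing $\zeta$ with it by \eqref{eq:PH} and \eqref{eq:below}, we get
\[
M_j-\tau_j(\zeta)\le2(M_i-\tau_i(\zeta))+O(\eta\delta w).
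\]
So (b) takes a shallow point of $Z_i$ to a shallow point of $Z_j$. This move does not decrease $\tau_2$, and it changes $\theta_2$ by $O(\eta\delta)$.

We claim that for shallow $\zeta\in Z_i$, the point $\zeta'$ in (a) satisfies $\theta_i(\zeta')=2t_i-\theta_i(\zeta)$. Otherwise $|\theta_i(\zeta')-t_i|\ge3/(2q)$. Suppose that $\zeta'$ lies to the right of $t_i$. A top point $\zeta_4$ of $Z_4$ has $\theta_i(\zeta_4)=t_i+o(1/q)$ and $\tau_i(\zeta_4)\le M_i$. The function $\tau_4$ increases with $\theta_i$, at a rate $\gtrsim\eta w$ within distance $1/(2q)$ of $t_i$. Therefore
\[
\tau_4(\zeta')-M_4\ge c\,\eta w/q-O(\eta\delta w)>0,
\]
contrary to \eqref{eq:below}. If $\zeta'$ lies to the left, use $p_0$ in the same way. The claim follows, and $\zeta'$ is again shallow.

\emph{Step 4: a commutator.} We work in the chart $(\theta,\tau)=(\theta_2,\tau_2)$. Put $h(\theta)=H(\theta,M_2,\epsilon_2,0)$, and define $x_i$ by $\theta_i(x_i,M_2)=t_i$. Then $x_i=t_i-\eta_iP_*+O(\eta\delta)$, where $P_*=P(t_2,M_2,\epsilon_2,0)$. Shallow points have $\tau=M_2+O(\eta\delta)$. By Taylor's formula, the $i$-th reflection takes such a point $(\theta,\tau)$ to $(\theta^*,\tau^*)$ with
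\begin{align*}
\theta^*&=2x_i-\theta+O(\eta\delta),\\
\tau^*-\tau&=\eta_i\bigl(h(\theta)-h(2x_i-\theta)\bigr)+O(\eta^2\delta)=2\eta_ih'(x_i)(\theta-x_i)+O(\eta\delta^3+\eta^2\delta).
\end{align*}
Start at a top point of $Z_2$ and apply the reflections $1,2,3,1,2,3$, each preceded by a move (b). Up to the stated errors, the first three send $\theta$ to $2\bar x-\theta$, where $\bar x=x_1-x_2+x_3$. Their total increment of $\tau$ is affine in $\theta$. So the six increments add up to twice its value at $\bar x$, which is $4D$ with
\[
D=\eta_1h'(x_1)(x_3-x_2)+\eta_3h'(x_3)(x_2-x_1).
\]
The order $3,2,1,3,2,1$ gives $-4D$. In both cases the final point has $\tau\le M_2$. Hence $D=O(\eta\delta^3+\eta^2\delta)$.

Substitute the expansion of $x_i$. The terms containing $P_*$ cancel up to $O(\eta^2\delta)$, and we obtain
\[
\eta_1h'(t_1)(t_3-t_2)-|\eta_3|h'(t_3)(t_2-t_1)=O(\eta\delta^3+\eta^2\delta).
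\]
The larger of the two terms has modulus $\gtrsim\eta\delta w/d$. So their ratio is $1+O(\rho)$, where $\rho=d(\delta^2+\eta)/w\to0$. Introduce the slopes
\[
\sigma_1=\frac{t_2-t_1}{1/p_1-1/q}=q\,\frac{k_2-k_1}{q-p_1}-k_2,\qquad
\sigma_3=\frac{t_3-t_2}{1/q-1/p_3}=q\,\frac{k_3-k_2}{p_3-q}-k_2 .
\]
By \eqref{eq:eps}, the divided differences of $\epsilon$ as a function of $1/p$, over $(q,p_3)$ and over $(p_1,q)$, have ratio $1-(1+o(1))d/(2q)$. Consequently
\begin{equation}\label{eq:slopes}
\frac{\sigma_3}{\sigma_1}=\frac{h'(t_3)}{h'(t_1)}\Bigl(1-(1+o(1))\frac d{2q}+O(\rho)\Bigr).
\end{equation}

\emph{Step 5: arithmetic.} Fix a small $\kappa>0$, and suppose first that $wd\ge\kappa$. Then $\rho=o(d/q)$, and $h'(t_3)/h'(t_1)=1+O(\delta/w)=1+o(d/q)$. Also $\sigma_1=O(\delta q^2)=o(q)$. So \eqref{eq:slopes} gives $0<|\sigma_3-\sigma_1|=o(d)$. But $(\sigma_3-\sigma_1)/q$ is a rational number with denominator at most $d^2$. Hence $|\sigma_3-\sigma_1|\ge q/d^2$, which is impossible since $d\le\log^2q$.

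Suppose now that $wd<\kappa$. If $t_2=w$, then $|k_i-k_2|\le\delta p_i+wd<1$. So the $k_i$ are equal, contrary to $t_1<t_2$. If $t_2=1-w$, the same estimate shows that the integers $p_i-k_i$ are equal. Then $\sigma_1=\sigma_3$ and $\delta\asymp wd/q$, so again $\rho=o(d/q)$. By \eqref{eq:PH}, $|h'|$ decreases near $1$. Thus the right side of \eqref{eq:slopes} is less than $1$, a contradiction.
\end{proof}

\section{The kernel of the linearized operator}\label{sec:ker}

We first put the pairing lemma in a form suited to real singularities.

\begin{lem}\label{lem:real}
Let $\mu_n\to\mu\in(0,1)$, and let $g_n:\R/2\pi\Z\to[-\infty,0]$ have maximum $0$. Then the following cannot hold for all $q\in Q$: whenever $g_n(\varphi_n)$ is bounded along a subsequence, there are $j_n\not\equiv0\pmod q$ with
\begin{equation}\label{eq:twice}
g_n(\varphi_n)\le g_n(T_q^{j_n}\varphi_n)+\log(T_q^{j_n})'(\varphi_n)+o(1),
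\end{equation}
where $T_q$ is computed at $\mu_n$.
\end{lem}

\begin{proof}
Otherwise let $g(\varphi)=\limsup_{n\to\infty,\,\psi\to\varphi}g_n(\psi)$. This function is upper semicontinuous with maximum $0$. It satisfies \eqref{eq:twice} at every point, for some $j\not\equiv0$, with no error term. So does the maximum $\bar g$ of its four images under the axial symmetries.

Regard $\bar g-\log\Theta_\mu'$ as a function of $x$, and add a constant to make its maximum $0$. Let every $Z_q$ be the part of $[0,1]\times[-r,r]$ on or below its graph, and put
\[
\Phi_\epsilon(x,\tau)=\bigl(X_{\mu+\epsilon}(x),\ \tau-\log X_{\mu+\epsilon}'(x)\bigr).
\]
At $\tau=\epsilon=\eta=0$ we have $P=V$ and $H=-V'$, so \eqref{eq:PH} follows from \eqref{eq:signs}. Property (a) follows from \eqref{eq:twice}, and (b) is trivial. This contradicts Lemma~\ref{lem:pair}.
\end{proof}

\begin{prop}\label{prop:estimate}
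There is $n_0$ such that, for all $s\ge n_0$ and $|\mu-\mu_0|\le1/n_0$,
\[
\|f\|_s\le C_s\Bigl(\|f\|_{s-1}+\sum_{q\in Q,\ q\le n_0}\|(A_qf)'\|_{s-1}\Bigr).
\]
\end{prop}

\begin{proof}
Suppose not. Then for every large $n$ there are $s\ge n$, a parameter $\mu_n$ within $1/n$ of $\mu_0$, and $f_n$ with $\|f_n^{(s)}\|_0=1$, for which the bracket (with $n_0=n$) is as small as we like. Differentiate $s$ times the identity $\sum_jf_n\circ T_q^j=(A_qf_n)\circ\Theta_q$. We may arrange that
\[
\Bigl|\sum_{j=0}^{q-1}\bigl(f_n^{(s)}\circ T_q^j\bigr)\bigl((T_q^j)'\bigr)^s\Bigr|\le e^{-s^2}\qquad(q\in Q,\ q\le n).
\]
Then $g_n=\frac1s\log|f_n^{(s)}|$ satisfies \eqref{eq:twice}, contrary to Lemma~\ref{lem:real}.
\end{proof}

\begin{prop}\label{prop:kernel}
If $f\in C^\infty$ and $A_qf$ is constant for all $q\in Q$, then $f\in\cE_\mu$.
\end{prop}

\begin{proof}
The hypothesis is invariant under the axial symmetries. So we may assume that $f$ is real, non-constant, and even or odd under each of them.

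\emph{Step 1: $f$ is analytic.} Put $N_n(\varphi,\varrho)=\sum_{l=1}^n|f^{(l)}(\varphi)|\varrho^l/l!$. Let $\varrho_n(\varphi)\in(0,\infty]$ be the radius at which $N_n=1$, and let $\varrho_n^*$ be its minimum over $\varphi$. If $f$ is not analytic, then $\varrho_n^*\to0$. Put $g_n=\log(\varrho_n^*/\varrho_n)$.

Suppose that $g_n(\varphi_n)$ is bounded, so that $\varrho=\varrho_n(\varphi_n)\to0$. Apply the method of majorants to $f=\mathrm{const}-\sum_{j\ne0}f\circ T_q^j$. For some $j\ne0$ it gives
\[
N_n(T_q^j\varphi_n,\varrho')\ge1/q,\qquad\varrho'=(T_q^j)'(\varphi_n)\,\varrho\,(1+C\varrho).
\]
The terms of any fixed order contribute $o(1)$ to this sum. So multiplying $\varrho'$ by any fixed factor greater than $1$ makes the sum exceed $1$, for large $n$. Thus $\varrho_n(T_q^j\varphi_n)\le(1+o(1))\varrho'$. This is \eqref{eq:twice}, and contradicts Lemma~\ref{lem:real}.

\emph{Step 2: $f$ is holomorphic for $|\Im x|<\beta_\mu$.} Suppose that its maximal strip has width $\beta<\beta_\mu$. Put
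\[
\Phi_\epsilon(x,\tau)=\bigl(\Re X_{\mu+\epsilon}(x+i\beta-i\tau),\ \beta-\Im X_{\mu+\epsilon}(x+i\beta-i\tau)\bigr).
\]
At $\tau=\epsilon=\eta=0$ we have $H=-\Im V(x+i\beta)$ and
\[
P=\Re V(x+i\beta)=V(x)-\int_0^\beta\Im V'(x+iy)\,dy .
\]
So \eqref{eq:PH} again follows from \eqref{eq:signs}.

Let $W_q$ be the set of $\theta+iy$, $y\ge0$, such that $f\circ\Theta_q^{-1}$ continues analytically along the segment from $\theta$ to $\theta+iy$. It is relatively open, and the continuation is single-valued on it. For small $r$, let $Z_q$ be the set of $(x,\tau)\in[0,1]\times[-r,r]$ with $X_q(x+i\beta-i\tau)\notin W_q$. For large $q$ we have $Z_q\subset\{\tau\le0\}$. Maximality of $\beta$ shows that $Z_q\neq\emptyset$ and $M_q\to0$.

If $\theta+iy\notin W_q$, then $\theta+4j/q+iy\notin W_q$ for some $j\not\equiv0$, because $A_qf$ is constant. By the symmetries of $f$, this gives (a). Next, the segment from $\theta$ to such a point, read in the coordinate of $q'$, cannot stay in $W_{q'}$. Its first exit point gives (b). This contradicts Lemma~\ref{lem:pair}.

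\emph{Step 3: $f$ has at most four singular points.} By Step 2, $f$ is holomorphic on the sphere minus the slits $\{z\in[1/\mu,\infty]\}$. We have $\sn^2(K(t+\varpi_q))=1/(m_q\sn^2Kt)$. Together with \eqref{eq:m}, this shows that the preimage of the slits under $\pi_q$ is
\begin{equation}\label{eq:slit}
\{t\pm\varpi_q:\ t\in\R,\ \operatorname{dist}(t,2\Z)\le1-2/q\}.
\end{equation}
The identity $\sum_jf\circ\pi_q(\theta+4j/q)=\mathrm{const}$ holds for $|\Im\theta|<\beta_q$. By the deck transformation, it holds on the other half of the torus with the same constant.

Take $q=3$. The translates of \eqref{eq:slit} by multiples of $4/3$ have disjoint interiors. So near an interior point of a segment, two of the three terms are holomorphic, and the third extends. Thus $f$ is holomorphic on the sphere, except at the four points where $z=1/\mu$.

\emph{Step 4: these are at most simple poles.} By symmetry it is enough to treat one point. Its preimages are $\theta_\pm=1+\varpi_q\pm2/q$. Since $q$ is odd, no other singular point lies on their orbit. The deck transformation takes $\theta_-+t$ to $\theta_+-t$. Therefore $f+f\circ\iota_q$ is holomorphic at the point, where $\iota_q$ is the local involution induced by $\theta_++t\mapsto\theta_+-t$.

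Use the coordinate $\xi=1/(z-1/\mu)$. By Lemma~\ref{lem:invol}, the group generated by the $\iota_q$, $q\in Q$, contains germs of even word length
\[
R_1(\xi)=\xi+B+O(\xi^{-2}),\qquad R_2(\xi)=\xi+A\xi^{-3}+O(\xi^{-4}),
\]
with $A,B$ real and non-zero. The functions $f\circ R_i^{\pm1}-f$ are bounded near $\infty$.

Let $|\xi|$ be large. If $|\Re\xi|\ge|\xi|/10$, one of $R_1^{\pm1}$ decreases $|\xi|$ by a fixed amount. Otherwise $\Re\xi^{-4}\ge|\xi|^{-4}/2$, and one of $R_2^{\pm1}$ decreases $|\xi|$ by at least $c|\xi|^{-3}$. After $O(|\xi|^4)$ steps we reach a fixed compact annulus. Hence $f=O(|\xi|^4)$, and the singularity is at worst a pole. Since $f\circ R_1-f$ is bounded, its order is at most one.

The functions on the sphere with at most simple poles at these four points form a space of dimension five. It is the complexification of $\cE_\mu$.
\end{proof}

\section{Complex eccentricity and the cokernel}\label{sec:coker}

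For part (2) we use centrally symmetric tables, so $f$ is $\pi$-periodic. Then $L_q(f)$ has period $\ell_q$, where $\ell_q=2/q$ for odd $q$ and $\ell_q=4/q$ for even $q$. Let $Y_q$ be the space of smooth $\ell_q$-periodic functions modulo constants. Put $R=\{3\}\cup F$ and $Y=\bigoplus_{q\in R}Y_q$. When $\sum_F1/q$ is small, all $q\in F$ are large, and $\sum_R\ell_q$ is close to $2/3$.

\begin{prop}\label{prop:coker}
There is $c>0$ such that, if $\sum_F1/q<c$, the operator $(A_q)_{q\in R}:C^\infty(\R/\pi\Z)\to Y$ has dense range for all real $\mu$ near $\mu_0$ outside a discrete set.
\end{prop}

Let $\mu$ vary in a small complex disc $\D$ centered at $\mu_0$. The quantities $m_q$, $\varpi_q$, $X_q$, $\pi_q$ and $V$ depend holomorphically on $\mu$. We consider series
\begin{equation}\label{eq:series}
G_q(\theta)=\sum_{k\ge1}c_{q,k}\bigl(e^{-2\pi ik\theta/\ell_q}+e^{2\pi ik(\theta+2\varpi_q)/\ell_q}\bigr).
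\end{equation}
These are $\ell_q$-periodic and even about $1-\varpi_q$. Let $b_q\le\infty$ be the height up to which the series converges. If $b_q$ is finite, $G_q$ has a singular point on $\Im\theta=b_q$ in every period. We call the curve $\Im X_q(x)=b_q$ the \emph{wall} of $G_q$. By evenness, $G_q$ descends to a holomorphic function on the disc $\pi_q\{-\beta_q\le\Im\theta<\min(b_q,\beta_q)\}$ in the sphere.

Fix small numbers $y_1\gg y_2\gg y_3\gg y_4>0$ and a small $\kappa>0$, and then shrink $\D$. In the band $-y_1\le\Im x\le-y_4$ we have $\Im X_q(x)\asymp\Im x$ and $\arg X_q'=O(\Im x)$, with constants independent of the $y_i$. A \emph{relation} at $\mu$ is a family $(G_q)_{q\in R}$, not all zero, with all $b_q\ge-y_2$ and
\[
\sum_{q\in R}G_q\circ X_q=\mathrm{const}\qquad\text{near }\Im x=-y_1 .
\]

\begin{lem}\label{lem:relation}
If $\mu$ is real and the range is not dense, there is a relation at $\mu$.
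\end{lem}

\begin{proof}
By the Hahn--Banach theorem and one integration, there are real $\ell_q$-periodic distributions $g_q$ of mean zero, not all zero, with $\sum g_q\circ\Theta_q$ constant. Since $|e^{4\pi ik\varpi_q/\ell_q}|<1$, each $g_q$ is the boundary value of the real part of a series \eqref{eq:series} with polynomially bounded coefficients. These series descend to holomorphic functions on the disc $|e^{i\varphi}|>1$ of the sphere. The real part of their sum has constant boundary values, so the sum is constant.
\end{proof}

We will use the following observation twice.

\begin{lem}\label{lem:wall}
Suppose that in some box the level curves of the functions $\Im X_q$ are graphs over $\Re x$, and that at every point their slopes are strictly ordered by $q$. Suppose that the lower envelope of the walls crosses the box from left to right, and that $\sum G_q\circ X_q$ extends holomorphically across it. Then each wall contributes at most one arc to the envelope, and the image of that arc under $X_q$ has length at most $\ell_q$.
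\end{lem}

\begin{proof}
The slope decreases at each corner of a lower envelope, so $q$ is monotone along it. On the interior of the arc of $G_q$, all the other terms are holomorphic. So $G_q$ extends across it, and it cannot contain a full period.
\end{proof}

\begin{lem}\label{lem:fredholm}
If $\sum_F1/q$ is small enough, the set of $\mu\in\D$ admitting a relation is either discrete or all of $\D$.
\end{lem}

\begin{proof}
Let $\Pi$ be the part of the band where $\kappa\le\Re x\le1-\kappa$. For real $\mu$ we have $\Im z<0$ on $\Pi$, so by \eqref{eq:V} the slopes are strictly ordered by $q$. This persists for $\mu\in\D$, uniformly in $F$, because for large $q\neq q'$
\begin{equation}\label{eq:order}
\log X_q'-\log X_{q'}'=(q^{-2}-q'^{-2})\bigl(\Gamma V'+o(1)\bigr).
\end{equation}
The $X_3$-width of $\Pi$ is at least $0.9$, while $\ell_3=2/3$ and $\sum_F\ell_q$ is small. So $\Pi$ is wider than all the periods together. By Lemma~\ref{lem:wall}, every relation has $b_q\ge-y_3$ for all $q$: otherwise the envelope would cross $\Pi$.

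Now fix $\mu\in\D$. Start on the left side of $\Pi$ at height $-\sqrt{y_2y_3}$. Follow a level curve of each $\Im X_q$ in turn, in order of decreasing slope, for slightly more than the period $\ell_q$. This broken line stays in $\Pi$. It is the lower envelope of curves $\Im X_q=b_q^*$ with $-y_2<b_q^*<-y_3$. Choose a closed segment $S_q\subset\{\Im\theta=b_q^*\}$ of length $\ell_q$ in the interior of the image of each arc.

Consider the Hilbert space of coefficients with $\sum_{q,k}|c_{q,k}|^2e^{4\pi kb_q^*/\ell_q}<\infty$, together with a constant $c_0\in\C$. Map it to $\bigoplus L^2(S_q)$ by
\[
(c_{q,k},c_0)\longmapsto\Bigl(G_q+\sum_{q'\ne q}G_{q'}\circ X_{q'}\circ X_q^{-1}-c_0\Bigr)\Big|_{S_q}.
\]
Keep the $S_q$ fixed and vary $\mu$ slightly. This operator depends holomorphically on $\mu$. It is a fixed left-invertible operator plus a compact one, since each $G_{q'}$ is evaluated strictly below $\Im\theta=b_{q'}^*$.

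Every relation lies in its kernel, because $b_q\ge-y_3$. Conversely, a non-zero element of the kernel is a relation, by uniqueness of $L^2$ boundary values. A finite-dimensional reduction now shows that the set in question is locally the common zero set of a family of holomorphic functions of $\mu$. Since $\D$ is connected, the lemma follows.
\end{proof}

It remains to find one $\mu\in\D$ with no relation. We need an invariant of the triangular orbits. Put $\chi(\theta)=(1-m_3z)/(1-\mu z)$, where $z=\sn^2(K\theta\,|\,m_3)$, and $\chi_j=\chi(\theta+4j/3)$. Modulo $2\Z+2\varpi_3\Z$, the function $\chi$ has a double zero at $1+\varpi_3$. It has simple poles with opposite residues at $1+\varpi_3\pm2/3$. So the sum and the product of $\chi_0,\chi_1,\chi_2$ have no poles, and
\[
I(\mu)=\chi_0\chi_1\chi_2/(\chi_0+\chi_1+\chi_2)^3
\]
does not depend on $\theta$. For $0<\mu<1$ and $\theta=0$, the $\chi_j$ are positive and not all equal, so $I<1/27$. Also $I\to1/27$ as $\mu\to0$. Hence $I$ is a non-constant analytic function, and we can fix $\mu\in\D$ with $I(\mu)\notin\R$. This $\mu$ is not real, so $0<|\Re\varpi_\mu|<1/2$.

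\begin{lem}\label{lem:none}
If $\sum_F1/q$ is small enough, there is no relation at this $\mu$.
\end{lem}

\begin{proof}
Suppose that there are relations for sets $F_n$ with $\sum_{F_n}1/q\to0$. Let $\Sigma_n=\sum_{q\in F_n}G_q\circ X_q$. Passing to a subsequence, assume that $\min_{F_n}b_q\to y\in[-y_3,\infty]$.

\emph{Step 1: a natural boundary.} Let $y<\infty$, and let $x_0$ be a point with $\Im x_0=y$. Assume that $y<\beta_\mu$ or $\Re x_0=0$; in the second case we continue the $X_q$ along the band $|\Re x|<1/2$. We claim that the $\Sigma_n$ cannot extend from below to a fixed neighborhood of $x_0$ for infinitely many $n$.

The elliptic function $\Gamma V'$ is not real on any horizontal segment. Otherwise, by Schwarz reflection, its period lattice $2\Z+2\varpi_\mu\Z$ would be invariant under conjugation, and it is not. So any neighborhood of $x_0$ contains a box, centered on the line $\Im x=y$, on which $\Im\Gamma V'\ne0$. By \eqref{eq:order}, the slopes for $q\in F_n$ are strictly ordered there. The envelope of their walls converges to that line, while $\sum_{F_n}\ell_q\to0$. The claim follows from Lemma~\ref{lem:wall}.

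\emph{Step 2: $y\ge\beta_\mu$.} Suppose not, and let $U=\pi_\mu\{-\beta_\mu\le\Im x<y\}$. This is a disc in the sphere with analytic boundary. Regarded as a function on the sphere, $\Sigma_n$ is holomorphic on any given compact subset of $U$ for large $n$. Near $\Im\theta=-y_2$ we have
\begin{equation}\label{eq:G3}
\Sigma_n\circ\pi_3=\mathrm{const}-G_3 .
\end{equation}
On the torus, consider the set of $\theta$ for which the three vertices $\pi_3(\theta+4j/3)$ lie in $U$. Let $W$ be its component containing this line. By \eqref{eq:G3}, $\Sigma_n$ takes the same value at the three vertices, on any given compact subset of $W$ for large $n$.

The boundary of $W$ contains an analytic arc along which one vertex lies on $\partial U$. We may take the arc free of critical points of $\pi_3$ at all three vertices. If another vertex were in $U$ at some point of the arc, the equality of values would extend $\Sigma_n$ to a fixed neighborhood of the first vertex. This contradicts Step 1. So all three vertices move along $\partial U$, that is, horizontally in the coordinate $x$. Since $(dx/d\theta)^2$ is a constant multiple of $\chi$, the numbers $\chi_0,\chi_1,\chi_2$ have the same argument. Then $I(\mu)$ is real, contrary to our choice.

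\emph{Step 3: $G_3=0$.} Consider the rectangle $|\Re\theta-1|\le0.4$, $-y_2\le\Im\theta\le\tfrac32\beta_3$. For $\mu=\mu_0$, by \eqref{eq:slit}, its image under $\pi_3$ avoids the slit $\pi_\mu\{\Im x=\beta_\mu\}$. The same holds for $\mu\in\D$, if $\D$ was chosen small. By Step 2, $\Sigma_n$ is holomorphic on this image for large $n$.

The rectangle is wider than $\ell_3$. So \eqref{eq:G3} extends $G_3$ up to height $\frac32\beta_3$, and shows that it is even about $1+\varpi_3$. Being also even about $1-\varpi_3$, it is an elliptic function without poles. Hence $G_3=0$.

\emph{Step 4: the other terms vanish.} Now $\Sigma_n$ is constant, so Step 1 with $x_0=iy$ gives $y=\infty$. For large $n$, every $G_q$ with $q\in F_n$ is therefore holomorphic up to height $2\beta_q$. Continue the identity $\sum_{F_n}G_q\circ\Theta_q=\mathrm{const}$ to a small neighborhood of the point $\pi_\mu(1+\varpi_\mu)$. There each $\Theta_q$ is two-valued, with a single branch point $z=1/m_q$, and these points are distinct. Going around one of them changes only the corresponding term. So $G_q$ is even about $1+\varpi_q$, and $G_q=0$ as in Step 3. This contradicts the definition of a relation.
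\end{proof}

Proposition~\ref{prop:coker} follows from Lemmas~\ref{lem:relation}, \ref{lem:fredholm} and \ref{lem:none}.

\section{Nash--Moser argument and proof of the main theorem}\label{sec:proof}

Let $\cL(f)=(L_q(f))_{q\in R}\in Y$, for small $\pi$-periodic $f$. This map is built from compositions and a finite-dimensional implicit function, so it is smooth tame in the sense of \cite{Ham}. We use two results from that paper.
\begin{itemize}
\item If a smooth tame family of linear maps is invertible, and the family of inverses is continuous and tame, then the latter is smooth tame (\cite[II.3.1.1]{Ham}).
\item If the derivative of a smooth tame map between tame spaces has a smooth tame family of right inverses near a point, then the map has a smooth local right inverse through that point (\cite[III.1.1.3]{Ham}).
\end{itemize}

\begin{prop}\label{prop:inverse}
Let $\sum_F1/q$ be small, and let $\mu$ be a real parameter near $\mu_0$ for which $(A_q)_{q\in R}$ has dense range. Then $D\cL(f)$ has a smooth tame family of right inverses for $f$ near $0$, and $\ker D\cL(0)$ is infinite-dimensional.
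\end{prop}

\begin{proof}
Choose disjoint closed intervals $J_q\subset(0,\pi/2)$, $q\in R$, placed from left to right in order of increasing $q$, with $|\Theta_q(J_q)|>\ell_q$. This is possible since $\ell_3=2/3$ and $\sum_F\ell_q$ is small. By \eqref{eq:V}, the function $\log\Theta_q'-\log\Theta_{q'}'$ is strictly increasing on $(0,\pi/2)$ when $q<q'$. Choose constants $\kappa_q$ so that the graphs of $\log\Theta_q'-\kappa_q$ for consecutive periods cross between their intervals. Then, for some $\sigma>0$,
\begin{equation}\label{eq:contract}
\Theta_q'/\Theta_{q'}'<e^{\kappa_q-\kappa_{q'}-2\sigma}\quad\text{on }J_q,\qquad q'\ne q .
\end{equation}

Let $\psi_q$ be smooth, $2$-periodic and supported in $\Theta_q(J_q)+2\Z$, with $\sum_{j=0}^{q-1}\psi_q(\theta+4j/q)=1$. Represent elements of $Y$ by functions of mean zero, and put
\[
B(f)y=\sum_{q\in R}(\psi_qy_q/a_q)\circ u_q^{-1}.
\]
By \eqref{eq:DL}, $D\cL(f)B(f)=\mathrm{Id}+\cK(f)$. The $q'$-component of $\cK(f)y$ is a finite sum of weighted compositions of the $y_q$, $q\ne q'$, with the maps $u_q^{-1}\circ u_{q'}(\cdot+4j/q')$. By \eqref{eq:contract}, for small $f$ these maps have derivative at most $e^{\kappa_q-\kappa_{q'}-\sigma}$ on the supports of the weights.

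Use the equivalent norm $|y|_s=\max_qe^{s\kappa_q}\|y_q^{(s)}\|_0$. The top-order part of $\cK(f)$ has norm at most $Ce^{-s\sigma}$, with $C$ independent of $s$. The chain rule and interpolation give, for all $s\ge s_0$ and all $f$ in a fixed neighborhood of $0$,
\begin{equation}\label{eq:LY}
|\cK(f)y|_s\le\tfrac12|y|_s+C_s\bigl(\|y\|_{s-1}+\|f\|_{s+4}\|y\|_1\bigr).
\end{equation}
So $\mathrm{Id}+t\cK(f)$ is semi-Fredholm on $C^s$ for $0\le t\le1$, and hence Fredholm of index $0$.

The range of $D\cL(0)$ is dense. So there is a finite-rank operator $S:Y\to C^\infty(\R/\pi\Z)$, continuous in the $C^0$ norm, such that
\[
\cT(f)=D\cL(f)\bigl(B(f)+S\bigr)
\]
is invertible on $C^{s_0}$ when $f=0$. Put $s_1=s_0+1$. We claim that $\|y\|_{s_1}\le C\|\cT(f)y\|_{s_1}$ for $f$ near $0$. Otherwise there are $f_n\to0$ and unit vectors $y_n\in C^{s_1}$ with $\cT(f_n)y_n\to0$ in $C^{s_1}$. A subsequence of $y_n$ converges in $C^{s_0}$ to an element of $\ker\cT(0)$. By \eqref{eq:LY} the limit is non-zero, a contradiction.

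Thus $\cT(f)$ is injective of index $0$, hence invertible, on every $C^s$ with $s\ge s_1$. By \eqref{eq:LY} and interpolation,
\[
\|\cT(f)^{-1}y\|_s\le C_s\bigl(\|y\|_s+\|f\|_{s+4}\|y\|_{s_1}\bigr).
\]
The resolvent identity gives continuity, so $\cT^{-1}$ is smooth tame. The required right inverse is $\mathcal R(f)=(B(f)+S)\cT(f)^{-1}$.

Finally, the range of $\mathcal R(0)$ lies in the sum of a finite-dimensional space and the functions supported in $\bigcup J_q+\pi\Z$. So it has infinite codimension. It is a complement of $\ker D\cL(0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Part (1).} Suppose that no finite subset of $Q$ is rigid. Then for every $n$ there is a non-elliptic table within $C^n$-distance $1/n$ of $E$, with a $1/q$-caustic for all $q\in Q$, $q\le n$. Apply the implicit function theorem to the five parameters of an ellipse. After a similarity, the table becomes $\Omega(\mu_n,f_n)$, where $f_n\ne0$ is orthogonal to $\cE_{\mu_n}$ in $L^2$. Here $\mu_n\to\mu_0$, and $\|f_n\|_s\to0$ for every $s$.

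Fix $q\in Q$ and $s$. By \eqref{eq:quad} and interpolation,
\begin{equation}\label{eq:small}
\|(A_qf_n)'\|_{s-1}\le C\|f_n\|_s\|f_n\|_{s+8}=o(\|f_n\|_s).
\end{equation}
Proposition~\ref{prop:estimate} and interpolation then give $\|f_n\|_s\le C_s\|f_n\|_0$ for each $s$ and all large $n$. So a subsequence of $f_n/\|f_n\|_0$ converges in every $C^s$ to a smooth $f\ne0$, orthogonal to $\cE_{\mu_0}$. By \eqref{eq:small}, $A_qf$ is constant for all $q\in Q$. This contradicts Proposition~\ref{prop:kernel}.

\emph{Part (2).} By Proposition~\ref{prop:coker}, we can choose $\mu$ as close to $\mu_0$ as we like so that Proposition~\ref{prop:inverse} applies. Given $n$, choose a continuous linear map $l:C^\infty(\R/\pi\Z)\to\R^n$ which maps an $n$-dimensional subspace $H\subset\ker D\cL(0)$ isomorphically onto $\R^n$.

For $f$ near $0$, the space $(\mathrm{Id}-\mathcal R(f)D\cL(f))H$ lies in $\ker D\cL(f)$, and $l$ is still an isomorphism on it. Correcting $\mathcal R(f)$ by elements of this space gives a smooth tame family of right inverses for the derivative of $(\cL,l)$. The Nash--Moser theorem then gives a smooth family $f_t$, for small $t\in\R^n$, with
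\[
f_0=0,\qquad\cL(f_t)=0,\qquad l(f_t)=t .
\]
By Lemma~\ref{lem:reduce}, $\Omega(\mu,f_t)$ has a $1/q$-caustic for every $q\in R$. These invariant curves are $C^\infty$-close to those of the ellipse, so the envelopes of their chords are smooth convex curves. Ellipses depend on five parameters. For $n>5$, almost every $t$ therefore gives a table which is not an ellipse.
\end{proof}

\appendix

\section{Balanced indices and local involutions}

\begin{lem}\label{lem:balanced}
Each of the two hypotheses of Theorem~\ref{thm:main}(1) implies \eqref{eq:D}.
\end{lem}

\begin{proof}
If $Q$ is regular, all large $n$ are balanced for a suitable $\Lambda$. In the other case take $\Lambda=2$. The indices with $\Delta_n>\log^2q_n$ contribute a finite amount to $\sum1/q_n$, and we discard them. If $n$ is not balanced, move to one of $n\pm2$ at which $\Delta$ is less than half as large. After at most $\log_2\Delta_n$ moves we reach a balanced index $n'$, with $|q_{n'}-q_n|\le3\Delta_n$. Each $n'$ is reached from $O(\log\log q_{n'})$ indices. Hence
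\[
\sum_n\frac1{q_n\log\log q_n}\le C+C\sum_{n'\text{ balanced}}\frac1{q_{n'}} .\qedhere
\]
\end{proof}

\begin{lem}\label{lem:invol}
For any infinite set $Q$, the group generated by the involutions $\iota_q$, $q\in Q$, contains germs $R_1,R_2$ as in Step 4 of Proposition~\ref{prop:kernel}.
\end{lem}

\begin{proof}
Near $z=1/\mu$, the form $d\theta$ is proportional to $dz/\sqrt{z(z-1)(m_qz-1)}$, which is real. So $\iota_q$ is real analytic. Any involution $\xi\mapsto-\xi+O(1)$ at infinity has the form
\[
\iota_q(\xi)=2x_q-\xi+C_q(\xi-x_q)^{-2}+O(\xi^{-4}),
\]
since the identity $\iota_q^2=\mathrm{id}$ removes the terms $(\xi-x_q)^{-1}$ and $(\xi-x_q)^{-3}$. Here $x_q$ and $C_q$ are real.

Put $\nu=1/\mu-1/m_q$ and $t=(z-1/\mu)/\nu$. As $q\to\infty$, the form $d\theta$ becomes proportional to $dt/\sqrt{1+t}$. So $\iota_q$ converges, in the coordinate $t$, to the involution $\sqrt{1+t^*}=2-\sqrt{1+t}$. For this limit,
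\[
1/t^*=-1/t-1/2-t^2/32+O(t^3).
\]
Hence $x_q\sim-1/(4\nu)$ and $C_q\sim-1/(32\nu^3)$, with $\nu\to0$. So we can choose three periods, labelled $1,2,3$, such that the points $(x_i,C_i)$ are not collinear and $x_1\ne x_2$.

Take $R_1=\iota_2\iota_1$, so that $B=2(x_2-x_1)$, and $R_2=(\iota_3\iota_2\iota_1)^2$. Put $\bar\xi=\xi-(x_1-x_2+x_3)$. At the $j$-th of the six reflections in $R_2$, the displacement from the center is $(-1)^{j-1}\bar\xi+r_j+O(\xi^{-2})$. Here $(r_1,r_2,r_3)=(x_3-x_2,\,x_1-x_3,\,x_2-x_1)$, and the indices are read modulo $3$. Therefore
\begin{align*}
R_2(\xi)-\xi&=\sum_{j=1}^6(-1)^jC_j\bigl((-1)^{j-1}\bar\xi+r_j\bigr)^{-2}+O(\xi^{-4})\\
&=4(C_1r_1+C_2r_2+C_3r_3)\,\xi^{-3}+O(\xi^{-4}).
\end{align*}
The coefficient is non-zero because the three points are not collinear.
\end{proof}

\end{document}
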